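\documentclass[twoside,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{conjecture}[definition]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\Nod}{\mathcal{N}}
\newcommand{\nn}{\mathbf{n}}

\begin{document}
\title[A volume bound for the Kashaev invariant]{Tetrahedral forms at generic roots of unity and a volume bound for the Kashaev invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the exponential growth rate of the Kashaev invariant of any link in the 3-sphere is at most a universal constant times the simplicial volume of its complement. This is the upper half of the volume conjecture up to a constant factor. The same bound holds in the setting of the quantum modularity conjecture. The proof recovers the Kashaev invariant by interpolation from nearby roots of unity, where it is controlled by a state sum of tetrahedral forms. We obtain the conjectured constant $1$ for all links whose hyperbolic pieces are complements of the figure-eight knot, the Whitehead link, or the Borromean rings.
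\end{abstract}

\maketitle

\section*{Introduction}

A central question of quantum topology is how the quantum invariants of a link reflect the geometry of its complement. R.~Kashaev \cite{K1,K2} derived from the quantum dilogarithm a sequence of invariants $\langle L\rangle_N$ of a link $L\subset S^3$ and conjectured \cite{K3} that for a hyperbolic knot their growth rate is the volume. H.~Murakami and J.~Murakami \cite{MM} identified $\langle L\rangle_N$ with a value of the colored Jones polynomial and extended the conjecture to all knots in the form
\[
\lim_{N\to\infty}\frac{2\pi}{N}\log|\langle L\rangle_N|=\Vol(L).
\]
Here $\Vol(L)$ is the total volume of the hyperbolic pieces of the complement, that is, its suitably normalized simplicial volume. The conjecture has been studied one family at a time, see for example \cite{KT,Oh,vdV,Zh}. For arbitrary knots, S.~Garoufalidis and T.~L\^e \cite{GL} bounded the growth rate by a linear function of the crossing number. The crossing number, however, is not bounded by any function of the volume. A bound in terms of the volume was obtained by R.~Detcherry and E.~Kalfagianni \cite{DK} for different invariants, namely the Turaev--Viro invariants in the conjecture of Q.~Chen and T.~Yang \cite{CY}. Their theorem does not apply to $\langle L\rangle_N$, whose color is absent from the semisimple theory at the root of unity $e^{2\pi i/N}$. As far as we know, it has remained open whether the growth rate of $\langle L\rangle_N$ is bounded by any function of $\Vol(L)$.

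Our purpose is to settle this question. We show that there is a constant $C$ such that for every link $L\subset S^3$,
\begin{equation}\label{E:main}
\limsup_{N\to\infty}\frac{2\pi}{N}\log|\langle L\rangle_N|\le C\,\Vol(L).
\end{equation}
The same estimate holds near every rational point of the unit circle, in the regime of D.~Zagier's quantum modularity conjecture \cite{Za}; see Theorem~\ref{T:main}.

Our argument has a parallel in the theory of $\Psi$-systems of N.~Geer, R.~Kashaev, and V.~Turaev \cite{GKT}: semisimplicity is needed only generically. In that theory the Kashaev invariant belongs to the trivial flat connection, where no state sum is available. One moves to generic colors, contracts one tetrahedral form for each tetrahedron, and returns to the singular point by gauge invariance. The triangulations of \cite{GKT} contain the link as a Hamiltonian subgraph, and their size is not bounded in terms of the volume. We vary another parameter, the root of unity itself. Close to $e^{2\pi i/N}$ there are roots of unity of order greater than $N$. At each of them the $N$-dimensional module belongs to a $\Psi$-system, and the associated state sum can only decrease under Dehn filling. We recall these systems in Section~\ref{S:psi} and estimate their tetrahedral forms in Section~\ref{S:forms}.

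The estimates give a number $\gamma(Y)\ge0$ for every compact oriented 3-manifold $Y$ bounded by tori. In Section~\ref{S:growth} we bound $\gamma$ of a link exterior by the volume. This part follows the argument of \cite{DK}, which concerns the roots $e^{4\pi i/r}$; we need it, with one and the same constant, for all the families $e^{2\pi ik/r}$. The new step is the return to the singular point, carried out in Section~\ref{S:proof}. In place of gauge invariance we use interpolation. For $k$ large enough, depending on the link, the Kashaev invariant differs by at most $1$ from a linear combination of values at generic points, and the coefficients have polynomial size. The dependence on the link is absorbed by $k$ and does not affect the exponent.

Our constant $C$ is large, and we prove no lower bound on $|\langle L\rangle_N|$. We conjecture that the method gives \eqref{E:main} with $C=1$. In Section~\ref{S:examples} we confirm this for a class which includes all knots obtained from non-trivial torus knots and the figure-eight knot by iterated cabling, Whitehead doubling, and connected sum. Some members of this class were treated earlier by direct asymptotic analysis, which also gives lower bounds, see \cite{LT,Zh}.

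\section{$\Psi$-systems at roots of unity}\label{S:psi}

\subsection{The colored Jones polynomials}
We use the notation
\[
\{n\}=q^{n/2}-q^{-n/2},\qquad [n]=\{n\}/\{1\},\qquad \{n\}!=\{1\}\{2\}\cdots\{n\},
\]
with $\{0\}!=1$. Let $L\subset S^3$ be a non-empty link with components $L_1,\ldots,L_\ell$, all with zero framing. For a tuple of positive integers $\nn=(n_1,\ldots,n_\ell)$, let $J_\nn(L;q)$ be the invariant obtained by coloring $L_i$ with the $n_i$-dimensional simple $U_q(\sll_2)$-module $V_{n_i}$. Its value on the unknot is $[n_1]$. Set
\[
J'_\nn(L;q)=J_\nn(L;q)/[n_1],\qquad |\nn|=\max_i n_i .
\]
Both $J_\nn$ and $J'_\nn$ lie in $\Z[q^{\pm1/4}]$, and the exponents of $q$ in each of them are congruent modulo $\Z$, see \cite{Le}. Hence for $|q|=1$ their absolute values do not depend on the choice of $q^{1/4}$ and do not change under $q\mapsto q^{-1}$.

For $\xi\in\Q$ with denominator $N$, set
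\[
\langle L\rangle(\xi)=J'_{(N,\ldots,N)}(L;e^{2\pi i\xi}).
\]
By \cite{MM}, the Kashaev invariant satisfies $|\langle L\rangle_N|=|\langle L\rangle(1/N)|$.

\begin{lemma}\label{L:size}
There is a constant $c_L>0$ such that for all $\nn$, the coefficients in the expansion $J'_\nn(L;q)=\sum_e\lambda_eq^e$ satisfy $\sum_e|\lambda_e|\le \exp(c_L|\nn|)$, and $\lambda_e=0$ for $|e|>c_L|\nn|^2$.
\end{lemma}

Bounds of this kind are due to Garoufalidis and L\^e \cite{GL}. The short argument is reproduced in the Appendix.

\subsection{The tetrahedral form}
Let $q$ be a primitive $r$-th root of unity with $r\ge3$. For each such $q$ we fix a fourth root $q^{1/4}$ which is a primitive $4r$-th root of unity. Note that
\begin{equation}\label{E:sin}
4/r\le|\{n\}|\le2\quad\text{and}\quad |[n]|\le r\qquad\text{for } 1\le n\le r-1 .
\end{equation}
The modules $V_1,\ldots,V_{r-1}$ represent the simple objects of a modular category, and so form a $\Psi$-system in the sense of \cite{GKT}. Its multiplicity spaces have dimension at most one. Its tetrahedral form is thus a collection of numbers, which in the symmetric normalization are the quantum $6j$-symbols of \cite{TV}. We recall their absolute values, cf.\ \cite{KL}.

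Label the edges of a tetrahedron by $a=(a_1,\ldots,a_6)\in\{0,\ldots,r-2\}^6$, where the label $j$ stands for $V_{j+1}$. The labeling is \emph{admissible} if the three labels on every face satisfy the triangle inequalities and have an even sum not exceeding $2r-4$. Let $P_1,\ldots,P_4$ be the half-sums of the labels on the four faces. Let $Q_1,Q_2,Q_3$ be the half-sums of the labels remaining after deletion of a pair of opposite edges. The $6j$-symbol $S_q(a)$ of an admissible labeling satisfies
\begin{equation}\label{E:6j}
\begin{split}
|S_q(a)|=|\{1\}|&\cdot\left|\frac{\prod_{i,j}\{Q_j-P_i\}!}{\prod_i\{P_i+1\}!}\right|^{1/2}\\
&\cdot\left|\sum_z\frac{(-1)^z\{z+1\}!}{\prod_i\{z-P_i\}!\,\prod_j\{Q_j-z\}!}\right| ,
\end{split}
\end{equation}
where $\max_iP_i\le z\le\min(Q_1,Q_2,Q_3,r-2)$. The arguments of all factorials in \eqref{E:6j} lie between $0$ and $r-1$. Set
\[
\|S_q\|=\max_a|S_q(a)|,
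\]
the maximum being taken over admissible labelings.

\subsection{The norm of a 3-manifold}
From now on, a \emph{manifold} is a compact oriented 3-manifold whose boundary is a possibly empty union of tori. Triangulations are allowed to be singular, that is, obtained by arbitrary pairings of faces. The exterior of a link $L$ is denoted by $X_L$.

The $SU(2)$ topological quantum field theory at $q^{1/4}$ assigns to a torus a Hermitian space of dimension $r-1$, see \cite{BHMV,Tu}. The colored cores of a solid torus form an orthonormal basis of this space, so the Hermitian form is positive definite for every choice of the primitive root. A manifold $Y$ determines, up to a scalar of modulus one, a vector in the tensor product of the spaces of its boundary tori. Denote the norm of this vector by $\|Y\|_q$. Set $\eta=|\{1\}|/\sqrt{2r}$, so that $r^{-3/2}\le\eta\le1$.

\begin{proposition}\label{P:tqft}
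The norm has the following properties.
\begin{enumerate}
\item[(i)] It is multiplicative under disjoint union. If $Y$ is obtained from $Y'$ by identifying two boundary tori, then $\|Y\|_q\le\sqrt r\,\|Y'\|_q$.
\item[(ii)] If $DY$ is the double of $Y$, then $\|Y\|_q^2=\|DY\|_q$. For a closed oriented surface $\Sigma$ of genus $g$, we have $\|\Sigma\times S^1\|_q\le r^{3g}$.
\item[(iii)] For every link $L\subset S^3$,
\[
\|X_L\|_q^2=\eta^2\sum_{|\nn|\le r-1}|J_\nn(L;q)|^2 .
\]
\item[(iv)] Suppose that we are given a triangulation of a closed manifold $Y$, or an ideal triangulation of a manifold $Y$ with boundary. If it has $t$ tetrahedra and $e$ edges, then $\|Y\|_q^2\le r^{2e}\,\|S_q\|^t$.
\end{enumerate}
\end{proposition}

\begin{proof}
These are consequences of known results. Gluing along a torus acts as contraction with the duality pairing, whose norm is $\sqrt{r-1}$; this gives (i). The first claim of (ii) is the definition of the Hermitian form in \cite{BHMV}. The invariant of $\Sigma\times S^1$ is the dimension of the space of $\Sigma$, which for $g\geq2$ counts admissible labelings of a graph with $3g-3$ edges, and equals $1$ and $r-1$ for $g=0$ and $g=1$. The coordinates of the vector of $X_L$ in the orthonormal basis have absolute values $\eta|J_\nn(L;q)|$; this gives (iii), cf.\ \cite[Theorem 1.1]{DKY}.

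In the setting of (iv), the number $\|Y\|_q^2$ is the Turaev--Viro state sum. For closed $Y$ this is the Turaev--Walker theorem \cite{Tu,Ro}, and for ideal triangulations it is due to Benedetti and Petronio \cite{BP}, see also \cite{DKY}. The state sum has at most $r^e$ terms. Each term is a product of a factor $\eta^2$ for every non-ideal vertex, a factor $\pm[j+1]$ for every edge with label $j$, and a $6j$-symbol for every tetrahedron. Now use $\eta\le1$ and \eqref{E:sin}.
\end{proof}

\section{The tetrahedral forms near a rational point}\label{S:forms}

\subsection{Nodes}
Let $\alpha=h/c$ be a rational number in lowest terms, with $c\ge1$. For real $x>0$, set
\[
q_\alpha(x)=\exp\Big(2\pi i\Big(\alpha+\frac1{c^2x}\Big)\Big).
\]
In particular, $q_0(N)=e^{2\pi i/N}$. For an integer $k\ge1$, the set of \emph{nodes of level $k$} is
\[
\Nod_k=\{p/k\mid p\in\Z,\ p\ge3,\ \gcd(p,k)=1\}.
\]
If $x=p/k\in\Nod_k$, then $\alpha+1/(c^2x)=(hcp+k)/(c^2p)$, and the numerator is prime to $p$. Thus $q_\alpha(x)$ is a root of unity whose order $r$ is a multiple of $p$ and a divisor of $c^2p$. In particular,
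\begin{equation}\label{E:order}
kx\le r\le c^2kx .
\end{equation}
In the rest of this section we fix $\alpha$ and $k$, let $x\to\infty$ in $\Nod_k$, and put $q=q_\alpha(x)$. The constants implied by the symbol $O$ depend only on $\alpha$ and $k$.

\subsection{Quantum factorials}
Recall the Lobachevsky function
\[
\Lambda(u)=-\int_0^u\log|2\sin w|\,dw .
\]
It is odd and $\pi$-periodic, and $\Lambda(2u)=2\Lambda(u)+2\Lambda(u+\pi/2)$. The volumes of the regular ideal tetrahedron and octahedron are
\[
v_3=2\Lambda(\pi/6)=2\max|\Lambda|\qquad\text{and}\qquad v_8=8\Lambda(\pi/4),
\]
see \cite[Chapter 7]{Th}. The next lemma is a variant of an estimate of \cite{GL}; much finer results on such products may be found in \cite{BD}. What matters for us is that the main term is proportional to $x$, whereas the order $r$ is at least $kx$.

\begin{lemma}\label{L:fact}
Set $\delta=\pi/(cx)$. Uniformly in $0\le n\le r-1$,
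\[
\log|\{n\}!|=-\frac x\pi\,\Lambda(n\delta)+O(\log x).
\]
In particular, $\big|\log|\{n\}!|\big|\le \dfrac{v_3}{2\pi}\,x+O(\log x)$.
\end{lemma}

\begin{proof}
Put $f(u)=\log|2\sin u|$ and $\tilde f=\max(f,f(\pi/r))$. By \eqref{E:order}, the supremum of $|\tilde f|$ and the total variation of $\tilde f$ on an interval of length $\pi k$ are both $O(\log x)$. For $0<u\le\pi/r$ we have $\tilde f(u)-f(u)\le\log(\pi/(ru))$. Hence the integral of $\tilde f-f$ over a period is at most $2\pi/r$.

Let $\theta=\alpha+1/(c^2x)$. For $1\le j\le r-1$, the distance from $\pi j\theta$ to $\pi\Z$ is at least $\pi/r$, so that $\log|\{j\}|=\tilde f(\pi j\theta)$. Put $m=\lfloor n/c\rfloor$ and note that $m\delta\le n\delta/c\le\pi k$. Discarding the factors with $cm<j\le n$ changes $\log|\{n\}!|$ by $O(\log x)$. Write each remaining index as $j=ci+s$ with $0\le i<m$ and $1\le s\le c$. Then
\[
\pi j\theta\equiv w_s+(i+s/c)\delta\pmod\pi,\qquad w_s=\pi sh/c .
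\]
For a fixed $s$, the sum over $i$ is $\delta^{-1}$ times a Riemann sum with step $\delta$. It differs from $\delta^{-1}$ times the integral by at most the total variation of $\tilde f$. Therefore
\begin{align*}
\sum_{i=0}^{m-1}\tilde f\big(w_s+(i+s/c)\delta\big)
&=\frac1\delta\int_0^{m\delta}\tilde f(w_s+u)\,du+O(\log x)\\
&=\frac1\delta\int_0^{n\delta/c}f(w_s+u)\,du+O(\log x).
\end{align*}
In the second equality we moved the upper limit by less than $\delta$, at the cost of $O(\log x)$, and then replaced $\tilde f$ by $f$, at the cost of at most $2\pi k/(r\delta)\le2c$.

Since $h$ is prime to $c$, we have $\sum_{s=1}^cf(w_s+u)=f(cu)$. Summation over $s$ gives the main term
\[
\frac1\delta\int_0^{n\delta/c}f(cu)\,du=-\frac{\Lambda(n\delta)}{c\delta}=-\frac x\pi\,\Lambda(n\delta).\qedhere
\]
\end{proof}

\subsection{The size of the tetrahedral form}

\begin{lemma}\label{L:6j}
We have $\log\|S_q\|\le \dfrac{8v_3}{\pi}\,x+O(\log x)$.
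\end{lemma}

\begin{proof}
The sum in \eqref{E:6j} has at most $r$ terms, and each term contains $8$ factorials with exponent $\pm1$. The factor in front of the sum contains $16$ factorials with exponent $\pm\frac12$. The absolute values of these exponents add up to $16$. The claim follows from Lemma~\ref{L:fact}.
\end{proof}

\begin{remark}
For $q=e^{4\pi i/r}$ with $r$ odd, the number $8v_3$ may be replaced by the optimal constant $v_8$, see \cite{BDKY}. We shall need arbitrarily large levels $k$, and the essential feature of Lemma~\ref{L:6j} is that its constant does not depend on $k$.
\end{remark}

\section{The growth rate of a 3-manifold}\label{S:growth}

\subsection{Definition}
Write $\log^+y=\log\max(y,1)$.

\begin{definition}
The \emph{growth rate} of a manifold $Y$ is
\[
\gamma(Y)=\sup_{\alpha\in\Q,\ k\ge1}\ \limsup_{x\to\infty,\ x\in\Nod_k}\ \frac{2\pi}x\,\log^+\|Y\|_{q_\alpha(x)} .
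\]
\end{definition}

By \eqref{E:order}, factors bounded by a fixed power of $r$ have no effect on $\gamma$.

\begin{lemma}\label{L:glue}
The growth rate has the following properties.
\begin{enumerate}
\item[(i)] If $Y$ is obtained from $Y_1,\ldots,Y_m$ by identifying pairs of boundary tori, then $\gamma(Y)\le\sum_i\gamma(Y_i)$.
\item[(ii)] If $Y$ is a Seifert manifold, then $\gamma(Y)=0$.
\item[(iii)] If $Y$ is obtained from $Y_0$ by Dehn filling, then $\gamma(Y)\le\gamma(Y_0)$.
\item[(iv)] If $Y$ has a triangulation or an ideal triangulation with $t$ tetrahedra, then $\gamma(Y)\le8v_3t$. In particular, $\gamma(Y)$ is always finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (i) follows from Proposition~\ref{P:tqft}(i). Proposition~\ref{P:tqft}(ii) shows that $\gamma(\Sigma\times S^1)=0$ for every compact oriented surface $\Sigma$, including the disk. Every oriented Seifert manifold is obtained from such products by identifying boundary tori. Thus (i) implies (ii) and (iii).

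For an ideal triangulation, Proposition~\ref{P:tqft}(iv) and Lemma~\ref{L:6j} give
\[
2\log\|Y\|_q\le \frac{8v_3t}{\pi}\,x+O(\log x),
\]
where the implied constant now depends also on the triangulation. This is the required bound. An ordinary triangulation of $Y$ induces a triangulation of the closed manifold $DY$ with $2t$ tetrahedra. Since $\|Y\|_q^4=\|DY\|_q^2$, the same inequality follows.
\end{proof}

\subsection{Topological preliminaries}
The exterior of a non-split link splits along a canonical family of tori into Seifert manifolds and manifolds whose interiors carry complete hyperbolic metrics of finite volume. We call the latter the \emph{hyperbolic pieces} of the link. The hyperbolic pieces of an arbitrary link $L$ are those of its split components. Their total volume is $\Vol(L)$. We use the following theorem of J\o rgensen and Thurston \cite[Section 5.11]{Th}; a detailed proof is given in \cite{KR}.

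\begin{proposition}\label{P:JT}
There is a constant $K$ with the following property. If the interior of a connected manifold $Y$ has a complete hyperbolic metric of finite volume $\Vol(Y)$, then it contains a possibly empty link whose exterior in $Y$ has a triangulation with at most $K\Vol(Y)$ tetrahedra.
\end{proposition}

Set $C=8v_3K$.

\begin{lemma}\label{L:vol}
If $Y_1,\ldots,Y_m$ are the hyperbolic pieces of a link $L$, then
\[
\gamma(X_L)\le\sum_{i=1}^m\gamma(Y_i)\le C\,\Vol(L).
\]
\end{lemma}

\begin{proof}
The polynomial $J_\nn$ is multiplicative under split union. By Proposition~\ref{P:tqft}(iii), the split union of $L'$ and $L''$ satisfies
\[
\|X_{L'\sqcup L''}\|_q=\eta^{-1}\|X_{L'}\|_q\,\|X_{L''}\|_q .
\]
As $\eta^{-1}\le r^{3/2}$, we may assume that $L$ is non-split. The first inequality then follows from Lemma~\ref{L:glue}(i),(ii). By Proposition~\ref{P:JT}, each $Y_i$ is a Dehn filling of a manifold triangulated by at most $K\Vol(Y_i)$ tetrahedra. Lemma~\ref{L:glue}(iii),(iv) gives $\gamma(Y_i)\le C\Vol(Y_i)$.
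\end{proof}

\subsection{The Kashaev invariant}
The definition of $\gamma(X_L)$ involves only roots of unity, and only colors smaller than their order. The next theorem removes both restrictions.

\begin{theorem}\label{T:compare}
For every link $L\subset S^3$,
\begin{equation}\label{E:compare}
\gamma(X_L)=\sup_{\alpha\in\Q,\ b\ge1}\ \limsup_{x\to\infty}\ \frac{2\pi}x\,\log^+\max_{|\nn|\le bx}\big|J'_\nn(L;q_\alpha(x))\big| ,
\end{equation}
where $x$ runs over the positive real numbers.
\end{theorem}

We postpone the proof to Section~\ref{S:proof} and deduce our main result.

\begin{theorem}\label{T:main}
For every link $L\subset S^3$,
\[
\limsup_{N\to\infty}\frac{2\pi}N\log|\langle L\rangle_N|\ \le\ \gamma(X_L)\ \le\ C\,\Vol(L).
\]
More generally, for every matrix $\left(\begin{smallmatrix}h&h'\\c&c'\end{smallmatrix}\right)\in SL_2(\Z)$ with $c>0$,
\[
\limsup_{N\to\infty}\frac{2\pi}N\log\left|\langle L\rangle\Big(\frac{hN+h'}{cN+c'}\Big)\right|\ \le\ \gamma(X_L)\ \le\ C\,\Vol(L).
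\]
\end{theorem}

\begin{proof}
For the first claim, take $\alpha=0$, $b=1$, $x=N$, and $\nn=(N,\ldots,N)$ in Theorem~\ref{T:compare} and apply Lemma~\ref{L:vol}. For the second, put $x=N+c'/c$. The fraction
\[
\xi=\frac{hN+h'}{cN+c'}=\frac hc-\frac1{c^2x}
\]
has denominator $cx$, and $e^{-2\pi i\xi}=q_{-h/c}(x)$. Now take $\alpha=-h/c$ and $b=c$, and note that $x/N\to1$.
\end{proof}

For a hyperbolic knot, the quantum modularity conjecture \cite{Za} predicts that the second upper limit is a limit equal to $\Vol(L)$.

\begin{remark}
Combined with Lemma~\ref{L:glue}, the theorem also bounds the growth rate of $\langle L\rangle_N$ by $8v_3t$, where $t$ is the number of tetrahedra in any ideal triangulation of any manifold which yields $X_L$ by Dehn filling.
\end{remark}

\section{Proof of Theorem \ref{T:compare}}\label{S:proof}

We begin with a form of the classical Lagrange--Hermite interpolation formula. Equally spaced nodes behave badly near the ends of their range, but we only evaluate at its center.

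\begin{lemma}\label{L:interp}
Let $m\ge1$ be an integer, $d>0$, and $y_j=y_0+jd$ for $-m<j\le m$, where $y_0$ is real. Let $y_0\le x<y_0+d$ and $\rho\ge4md$. If $F$ is holomorphic near the disk $|z-x|\le\rho$, then
\[
|F(x)|\le2m^2\max_j|F(y_j)|+9^{-m}\max_{|z-x|=\rho}|F(z)| .
\]
\end{lemma}

\begin{proof}
Write $x=y_0+ud$ with $0\le u<1$, and set
\[
\ell_j=\prod_{i\ne j}\frac{u-i}{j-i},
\]
where all indices lie in $\{-m+1,\ldots,m\}$. By the residue theorem,
\[
F(x)-\sum_j\ell_jF(y_j)=\frac1{2\pi\sqrt{-1}}\oint_{|z-x|=\rho}\frac{F(z)}{z-x}\prod_j\frac{x-y_j}{z-y_j}\,dz .
\]
We have $|x-y_j|\le md\le\rho/4$, and so $|z-y_j|\ge3\rho/4$ on the circle. The product of the $2m$ fractions therefore has absolute value at most $9^{-m}$.

It remains to show that $|\ell_j|\le m$. Each factor $|u-i|$ is at most $\max(i,1-i)$. These upper bounds are at least $1$, and their product over all $i$ is $(m!)^2$. The denominator of $\ell_j$ has absolute value $(m-j)!\,(m+j-1)!\ge m!\,(m-1)!$. The claim follows.
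\end{proof}

Next we check that the colored Jones polynomials are functions to which this lemma applies. For $\alpha=h/c$ and a tuple $\nn$, let $F_\nn(z)$ be the value of $J'_\nn(L;q)$ at
\[
q^{1/4}=\exp\Big(\frac{\pi i}2\Big(\alpha+\frac1{c^2z}\Big)\Big).
\]
This function is holomorphic for $z\ne0$, and $|F_\nn(x)|=|J'_\nn(L;q_\alpha(x))|$ for $x>0$.

\begin{lemma}\label{L:disk}
Let $b\ge1$ and $B=c_L(b+4\pi b^2)$. If $|\nn|\le bx$ and $|z-x|\le x/2$, then $|F_\nn(z)|\le e^{Bx}$.
\end{lemma}

\begin{proof}
On this disk $|1/z|\le2/x$. A monomial $q^e$ with $|e|\le c_Lb^2x^2$ thus has absolute value at most $\exp(4\pi c_Lb^2x)$. Now apply Lemma~\ref{L:size}.
\end{proof}

\begin{lemma}\label{L:node}
Let $y\in\Nod_k$ and let $r$ be the order of $q=q_\alpha(y)$. If $|\nn|<r$, then $|F_\nn(y)|\le r^{3/2}\,\|X_L\|_q$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:tqft}(iii), we have $\eta\,|J_\nn(L;q)|\le\|X_L\|_q$. Hence, by \eqref{E:sin},
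\[
|F_\nn(y)|\le\frac{\|X_L\|_q}{\eta\,|[n_1]|}=\frac{\sqrt{2r}}{|\{n_1\}|}\,\|X_L\|_q\le r^{3/2}\,\|X_L\|_q.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:compare}]
Put $\gamma=\gamma(X_L)$. For $x\in\Nod_k$ and $q=q_\alpha(x)$, Proposition~\ref{P:tqft}(iii), \eqref{E:sin}, and \eqref{E:order} give
\[
\|X_L\|_q\le r^{1+\ell/2}\max_{|\nn|\le c^2kx}|J'_\nn(L;q)| .
\]
So $\gamma$ does not exceed the right-hand side of \eqref{E:compare}.

To prove the opposite inequality, fix $\alpha$, $b\ge1$, and $0<\varepsilon\le1/8$. Let $B$ be as in Lemma~\ref{L:disk}. Choose a power of two $k$ such that
\[
k\ge2b\qquad\text{and}\qquad 2(B+1)/k\le\varepsilon .
\]
The set $\Nod_k$ consists of the fractions $p/k$ with odd $p\ge3$. It is an arithmetic progression with difference $d=2/k$. By the definition of $\gamma$, there is $y_*$ such that
\begin{equation}\label{E:atnodes}
\|X_L\|_{q_\alpha(y)}\le\exp\Big(\frac{(\gamma+\varepsilon)y}{2\pi}\Big)\qquad\text{for all } y\in\Nod_k,\ y\ge y_* .
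\end{equation}

Let $x\ge2\max(y_*,3)$ and $|\nn|\le bx$. Put $m=\lceil Bx\rceil$, so that
\[
md\le 2(B+1)x/k\le\varepsilon x\le x/8 .
\]
Let $y_0$ be the largest node of level $k$ not exceeding $x$. The points $y_j=y_0+jd$ with $-m<j\le m$ satisfy $|y_j-x|\le\varepsilon x$. They are nodes of level $k$ and are greater than $y_*$. By \eqref{E:order}, the order $r_j$ of $q_\alpha(y_j)$ satisfies
\[
|\nn|\le bx<k(1-\varepsilon)x\le r_j\le2c^2kx .
\]
Therefore Lemma~\ref{L:node} and \eqref{E:atnodes} apply at every $y_j$, and
\[
\max_j|F_\nn(y_j)|\le(2c^2kx)^{3/2}\exp\Big(\frac{(\gamma+\varepsilon)(1+\varepsilon)x}{2\pi}\Big).
\]
Now use Lemma~\ref{L:interp} with $\rho=x/2$. By Lemma~\ref{L:disk}, the remainder term is at most $9^{-m}e^{Bx}\le1$. We obtain
\[
|F_\nn(x)|\le2(B+1)^2x^2\,(2c^2kx)^{3/2}\exp\Big(\frac{(\gamma+\varepsilon)(1+\varepsilon)x}{2\pi}\Big)+1 .
\]
The right-hand side does not depend on $\nn$, and $B$, $c$, $k$ do not depend on $x$. Hence the upper limit in \eqref{E:compare} is at most $(\gamma+\varepsilon)(1+\varepsilon)$. Letting $\varepsilon$ tend to $0$ completes the proof.
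\end{proof}

\section{Three hyperbolic links}\label{S:examples}

\subsection{The sharp bound}
The loss in our constant comes from Lemma~\ref{L:glue}(iv) and Proposition~\ref{P:JT}. The passage from the generic points to the Kashaev invariant loses nothing. This suggests the following statement.

\begin{conjecture}\label{C:sharp}
If the interior of a manifold $Y$ has a complete hyperbolic metric of finite volume, then $\gamma(Y)\le\Vol(Y)$.
\end{conjecture}

By Lemma~\ref{L:vol} and Theorem~\ref{T:main}, this would give \eqref{E:main} with $C=1$. We verify it for the exteriors of the figure-eight knot $\mathsf E$, the Whitehead link $\mathsf W$, and the Borromean rings $\mathsf B$. Their volumes are $2v_3$, $v_8$, and $2v_8$, respectively \cite{Th}.

For real $u$ and $\nu$, set
\[
g_u(\nu)=\Lambda(\nu-u)-\Lambda(\nu+u),\qquad s=\Lambda(u),\qquad s'=\Lambda(u+\pi/2).
\]
Recall that $\Lambda(2u)=2s+2s'$.

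\begin{lemma}\label{L:lob}
We have $g_u(\nu)\le\max(-2s,-2s')$ and $|s-s'|\le v_8/4$.
\end{lemma}

\begin{proof}
The function $g_u$ is absolutely continuous and $\pi$-periodic. Almost everywhere, its derivative $\log|\sin(\nu+u)|-\log|\sin(\nu-u)|$ has the sign of
\[
\sin^2(\nu+u)-\sin^2(\nu-u)=\sin2\nu\,\sin2u .
\]
So $g_u$ is monotone on $[0,\pi/2]$ and on $[\pi/2,\pi]$, and its values lie between $g_u(0)=-2s$ and $g_u(\pi/2)=-2s'$. In particular, $s-s'=g_{\pi/4}(u+\pi/4)$ lies between $-2\Lambda(\pi/4)$ and $2\Lambda(\pi/4)=v_8/4$.
\end{proof}

\subsection{Calculation of the growth rates}

\begin{proposition}\label{P:three}
We have $\gamma(X_{\mathsf E})\le2v_3$, $\gamma(X_{\mathsf W})\le v_8$, and $\gamma(X_{\mathsf B})\le2v_8$.
\end{proposition}

\begin{proof}
We keep the notation of Section~\ref{S:forms}. By Proposition~\ref{P:tqft}(iii), it suffices to estimate $J_\nn$ for $|\nn|\le r-1$. In each case $J_\nn$ is a sum of at most $r^2$ terms, and we estimate each term.

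\emph{The figure-eight knot.} By the formula of Habiro and L\^e, see \cite{Ma},
\[
J_n(\mathsf E;q)=[n]\sum_{l=0}^{n-1}\prod_{j=1}^l\{n-j\}\{n+j\}.
\]
A term with $n+l\ge r$ contains the factor $\{r\}=0$. Each of the other terms equals $\{n+l\}!/(\{1\}\,\{n-l-1\}!)$. By Lemma~\ref{L:fact}, the logarithm of its absolute value is at most $v_3x/\pi+O(\log x)$. Thus $\gamma(X_{\mathsf E})\le2v_3$.

\emph{The Whitehead link.} This link is the closure of a clasp, with color $n$, together with a circle, with color $n'$, surrounding its two strands. On the summand $V_{2l+1}$ of $V_n\otimes V_n$, the circle acts by the scalar $[n'(2l+1)]/[2l+1]$. The scalar by which the clasp acts is computed in \cite{Zh}. Up to a monomial factor, the result is the identity of Laurent polynomials
\[
J_{(n,n')}(\mathsf W;q)=\sum_{l=0}^{n-1}\sum_{i=0}^{n-1-l}[n'(2l+1)]\,q^{-n(i+l)}\prod_{j=1}^l\frac{(1-q^{n-i-j})(1-q^{i+j})}{1-q^j}.
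\]
The factor $[n'(2l+1)]$ has absolute value at most $2r^2$. The product over $j$ has the same absolute value as
\[
\frac{\{n-i-1\}!}{\{n-i-l-1\}!}\cdot\frac{\{i+l\}!}{\{i\}!}\cdot\frac1{\{l\}!},
\]
and all the arguments here are less than $r$. Put $u=l\delta/2$. By Lemma~\ref{L:fact}, the logarithm of this absolute value is
\[
\frac x\pi\Big(g_u\big((n-i-1)\delta-u\big)+g_u(i\delta+u)+\Lambda(2u)\Big)+O(\log x).
\]
By Lemma~\ref{L:lob}, the expression in the large parentheses is at most
\[
\max(-4s,-4s')+2s+2s'=2|s-s'|\le v_8/2 .
\]
Thus $\gamma(X_{\mathsf W})\le v_8$.

\emph{The Borromean rings.} Habiro's formula \cite{Ha} reads
\[
J_\nn(\mathsf B;q)=\sum_{l=0}^{\min_in_i-1}(-1)^l\,\frac{(\{l\}!)^2\,\{2l+1\}!}{\{1\}}\prod_{i=1}^3\begin{bmatrix}n_i+l\\2l+1\end{bmatrix},
\]
where the brackets are the quantum binomial coefficients. These are Laurent polynomials, so the terms with $2l+1\ge r$ vanish. If $2l+1<r\le n_i+l$ for some $i$, then the $i$-th binomial coefficient vanishes. Each remaining term is equal to
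\[
\frac{(-1)^l}{\{1\}}\left(\frac{\{l\}!}{\{2l+1\}!}\right)^2\prod_{i=1}^3\frac{\{n_i+l\}!}{\{n_i-l-1\}!},
\]
with all arguments less than $r$. Put $u=(l+\frac12)\delta$ and $\nu_i=(n_i-\frac12)\delta$. Note that $\Lambda(l\delta)=\Lambda(u)+O(x^{-1}\log x)$. By Lemma~\ref{L:fact}, the logarithm of the absolute value of the term is
\[
\frac x\pi\Big(\sum_{i=1}^3g_u(\nu_i)+2\Lambda(2u)-2\Lambda(u)\Big)+O(\log x).
\]
By Lemma~\ref{L:lob}, the expression in the large parentheses is at most
\[
\max(-6s,-6s')+2s+4s'=\max\big(4(s'-s),\,2(s-s')\big)\le v_8 .
\]
Thus $\gamma(X_{\mathsf B})\le2v_8$.
\end{proof}

Together with Lemma~\ref{L:vol} and Theorem~\ref{T:main}, the proposition gives the upper half of the volume conjecture, with the conjectured constant, for the following class.

\begin{theorem}\label{T:sharp}
Let $L\subset S^3$ be a link each of whose hyperbolic pieces is homeomorphic to $X_{\mathsf E}$, $X_{\mathsf W}$, or $X_{\mathsf B}$. Then
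\[
\limsup_{N\to\infty}\frac{2\pi}N\log|\langle L\rangle_N|\le\Vol(L),
\]
and the second estimate of Theorem~\ref{T:main} also holds with $C=1$.
\end{theorem}

Cabling and connected sum add only Seifert pieces to the exterior of a non-trivial knot. Whitehead doubling, with any twisting, adds a copy of $X_{\mathsf W}$, and Bing doubling adds a copy of $X_{\mathsf B}$. The theorem therefore applies to all knots built from non-trivial torus knots and $\mathsf E$ by the first three operations, and to the iterated Bing doubles of these knots.

\section*{Appendix}

We prove Lemma~\ref{L:size} by the $R$-matrix state sum, see \cite{KM,GL}. Put $N=|\nn|$. The module $V_n$ has a weight basis $e_0,\ldots,e_{n-1}$ with
\[
He_i=(n-1-2i)e_i,\qquad Ee_i=[n-i]e_{i-1},\qquad Fe_i=[i+1]e_{i+1},
\]
where $e_{-1}=e_n=0$. The $R$-matrix is
\[
q^{H\otimes H/4}\sum_{j\ge0}q^{j(j-1)/4}\,(\{1\}E)^j\otimes\frac{F^j}{[j]!},
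\]
with $[j]!=\{j\}!/\{1\}^j$. Its inverse has the same form up to signs and monomials. Hence, for $n,n'\le N$, every non-zero matrix entry of $R^{\pm1}$ on $V_n\otimes V_{n'}$ is a product of three factors: a signed monomial with exponent $O(N^2)$, a quantum binomial coefficient with upper index less than $N$, and a product of fewer than $N$ terms $\{i\}$ with $1\le i\le N$. For each of the last two factors, the absolute values of the coefficients add up to at most $2^N$, and the exponents are $O(N^2)$.

Present $L$ as the closure of a braid with $w$ crossings on $v$ strands, the first strand belonging to $L_1$. Leave this strand open and close the others. The resulting endomorphism of $V_{n_1}$ is a scalar, equal to $J'_\nn(L;q)$ up to a framing monomial with exponent $O(N^2)$. Its matrix entry at $e_0$ is a sum of at most $N^{2w+v}$ terms. Each term is a product of $w$ entries of $R^{\pm1}$ and $v-1$ monomials with exponents $O(N)$, which come from the quantum traces. The exponents of $J'_\nn(L;q)$ are therefore $O(N^2)$, with a constant depending only on the braid. The absolute values of its coefficients add up to at most $N^{2w+v}4^{wN}$. This proves the lemma.

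\end{document}
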